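\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{The sum of digits of primes in a rational base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{rational base numeration, substitutions, compact alphabets, Gowers norms, primes}
\subjclass[2020]{11A63, 11N05, 37B10}

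\begin{abstract}
We solve Gelfond's problem on the digit sums of primes for every rational base $p/q$. Apart from a congruence obstruction modulo $p-q$, these sums are equidistributed in residue classes, with a power saving. The result extends to digital products built from Lipschitz functions on the $p$-adic integers. We encode carries in a substitution on a compact alphabet and show that its twisted substitution operator has spectral radius less than one. This bounds the Gowers norms of a short window of digits, and we prove that one such window controls the sum over primes.
\end{abstract}

\maketitle

\section{Introduction}

Gelfond \cite{Gel} showed that the sum of digits in an integer base is equidistributed in residue classes, and asked whether this persists along the primes. Mauduit and Rivat \cite{MR10} proved that it does. Their theorem has been extended to Rudin--Shapiro sequences \cite{MR15}, to broad classes of automatic sequences \cite{Mul}, and to the Zeckendorf expansion \cite{DMS}. In each of these settings, the admissible digit strings are recognised by a finite automaton.

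No such automaton exists for the rational bases of Akiyama, Frougny and Sakarovitch \cite{AFS}. Let $p>q\ge1$ be coprime. Each integer $n\ge0$ has a unique finite expansion
\[
n=\frac1q\sum_{j\ge0}d_j(n)\Big(\frac pq\Big)^j,\qquad d_j(n)\in\{0,\dots,p-1\},
\]
and we write $s(n)=\sum_jd_j(n)$. For $q\ge2$, the language of these expansions is not context-free, and it is closely related to Mahler's problem on the powers of $3/2$. Morgenbesser, Steiner and Thuswaldner \cite{MST} proved that digit patterns are uniformly distributed on average, and found the mean value of $s$. Residue classes are harder, since they involve all digits at once. Following conjectures of Dekking \cite{Dek}, Cassaigne, Espinoza, Rigo and Stipulanti \cite{CERS} recently showed that in base $3/2$, the sum $s(n)$ is even for half of all integers $n$. To our knowledge, Gelfond's problem on primes has remained open for every $q\ge2$.

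One difficulty is that the integers occupy very few of the possible digit strings. The first $j$ digits record $n$ modulo $p^j$, whilst an integer of size $x$ has about $\log_{p/q}x$ digits. In base $3/2$, the relevant modulus is therefore about $x^{2.71}$.

Our first result solves the problem. The main term reflects the congruence $s(n)\equiv qn\pmod{p-q}$. Throughout, $\varpi$ denotes a prime.

\begin{theorem}\label{thm:gelfond}
Let $m\ge2$ and $g=\gcd(m,p-q)$. There is a $\sigma>0$ such that, for every $a\in\Z$,
\[
\#\{\varpi\le x\mid s(\varpi)\equiv a \bmod m\}=\frac gm\,\#\{\varpi\le x\mid q\varpi\equiv a\bmod g\}+O(x^{1-\sigma}).
\]
Moreover, $\alpha s(\varpi)$ is uniformly distributed modulo one for every irrational $\alpha$.
\end{theorem}

For instance, in base $3/2$ the digit sums of primes are equidistributed modulo every $m$. We deduce this from a more general estimate. Write $\tau(n)=\lfloor qn/p\rfloor$ for the map that deletes the lowest digit, $\Z_p=\varprojlim\Z/p^j\Z$, and $\e(t)=e^{2\pi it}$.

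\begin{theorem}\label{thm:main}
Let $\varphi\colon\Z_p\to S^1$ be Lipschitz with $\varphi(0)=1$, and put $f(n)=\prod_{j\ge0}\varphi(\tau^jn)$ for $n\in\N_0$. Suppose that $n\mapsto f(n+1)/f(n)$ is not uniformly continuous for the $p$-adic metric. Then there is a $\sigma>0$ such that
\[
\sup_{\vartheta\in\R}\Big|\sum_{n\le x}A(n)f(n)\e(\vartheta n)\Big|\ll x^{1-\sigma},
\]
where $A$ is the von Mangoldt function $\Lambda$, the M\"obius function $\mu$, or the constant $1$.
\end{theorem}

When $\varphi$ depends on one digit, the hypothesis excludes only the linear phases $f(n)=\e(\vartheta n)$, for which the conclusion is false (Example \ref{ex:digit}). We make no attempt to optimise $\sigma$, which is extremely small.

We phrase our recursion on carries in the framework of Ma\~nibo, Rust and Walton \cite{MRW}. They study a substitution on a compact alphabet through the operator that sums a function over the image of a letter, and prove quasi-compactness when superwords return often enough to a fixed finite set. We use such an operator for a substitution whose letters are $p$-adic cubes with carries, and we twist the operator by phases. Returns to the zero carry then force cancellation. No theorem of \cite{MRW} applies directly, since we work with complex weights and Lipschitz functions, for which we use an inequality of Doeblin--Fortet type \cite{DF}.

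Two ideas come from earlier work. Estimating Gowers norms by a recursion on carries is due to Konieczny \cite{Kon}. Eliminating blocks of digits by repeated Cauchy--Schwarz, until only a Gowers norm is left, is due to M\"ullner and Spiegelhofer \cite{MS,Spi}; see also \cite{DMS}. The version given here requires only that each block is nearly independent of one distinguished block. This is what allows us to work with so sparse a set of digit strings.

The paper is organised as follows. Section \ref{sec:num} collects basic properties of the numeration. The cube substitution and its operator are studied in Section \ref{sec:cube}. In Section \ref{sec:win} we cut the expansion into windows and approximate each by a function on the circle. Section \ref{sec:rem} shows how to remove all but one of them, and the main theorems are proved in Section \ref{sec:primes}.

\section{Rational base numeration}\label{sec:num}

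Fix coprime integers $p>q\ge1$, where $p$ need not be prime, and put
\[
\beta=\frac pq,\qquad \kappa=\frac{\beta}{\beta-1},\qquad \lambda=\frac{\log p}{\log\beta}\ge1 .
\]
Two points of $\Z_p$ are within distance $p^{-j}$ when they are congruent modulo $p^j$. As $q$ is a unit in $\Z_p$, we have $\beta\Z_p=p\Z_p$. For $n\in\Z_p$, define $d(n)\in\{0,\dots,p-1\}$ and $\tau(n)\in\Z_p$ by
\[
qn=d(n)+p\,\tau(n).
\]
The \emph{digits} of $n$ are $d_j(n)=d(\tau^jn)$. On $\N_0$, this agrees with the notation of the introduction. Summing the defining relation over the iterates of $n\in\N_0$ gives $s(n)\equiv qn\pmod{p-q}$.

\begin{lem}\label{lem:basic}
Let $j\ge0$.
\begin{enumerate}
\item For $n,t\in\Z_p$ and $0\le i\le j$, we have $\tau^i(n+\beta^jt)=\tau^i(n)+\beta^{j-i}t$.
\item The first $j$ digits define a bijection from $\Z/p^j\Z$ to $\{0,\dots,p-1\}^j$.
\item On $\Z$, the map $\tau^j$ is non-decreasing and $0\le n\beta^{-j}-\tau^j(n)\le\kappa$.
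\end{enumerate}
\end{lem}

\begin{proof}
Since $q(n+\beta t)=qn+pt$, adding $\beta t$ preserves $d$ and increases $\tau$ by $t$. This gives (1), and shows that the map in (2) is well defined. If $n$ and $n'$ share their first $j$ digits, then $n-n'=\beta^j(\tau^jn-\tau^jn')$. So the map is injective, and hence bijective. For (3), each step divides by $\beta$ and then rounds down by less than one.
\end{proof}

\begin{remark}
Sending $m$ to the increasing list of all $n$ with $\tau(n)=m$ extends to a continuous substitution on the compact alphabet $\Z_q$. For $q\ge2$ it has non-constant length. Its $j$-superwords are the fibres of $\tau^j$, and Lemma \ref{lem:basic}(3) locates them up to a bounded multiple of $\beta^j$.
\end{remark}

\begin{definition}
A \emph{weight} is a Lipschitz function $\varphi\colon\Z_p\to S^1$ with $\varphi(0)=1$. We write $f_j(n)=\prod_{i<j}\varphi(\tau^in)$ for $n\in\Z_p$. For $n\in\N_0$, we put $f(n)=\lim_jf_j(n)$ and $D(n)=f(n+1)/f(n)$. The weight is \emph{degenerate} if $D$ is uniformly continuous for the $p$-adic metric.
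\end{definition}

Let $L\ge1$ be a Lipschitz constant for $\varphi$. Lemma \ref{lem:basic}(1) and a geometric series give
\begin{equation}\label{eq:dist}
|f_j(n)-f_j(n')|\le Lp^{-i}\quad\text{whenever } n\equiv n'\pmod{p^{j+i}}.
\end{equation}

\begin{lem}\label{lem:D}
Let $n\in\N_0$ and $i\ge1$.
\begin{enumerate}
\item If one of the first $i$ digits of $n$ is $0$, then $D(n)=f_i(n+1)/f_i(n)$.
\item If the first $i$ digits of $n$ all equal $p-1$, then $D(n)=D(\tau^in)\,f_i(n+1)/f_i(n)$.
\end{enumerate}
In particular, $D$ is $p$-adically continuous on $\N_0$.
\end{lem}

\begin{proof}
We have $\tau(n+1)=\tau(n)$ if $d(n)<p-q$, and $\tau(n+1)=\tau(n)+1$ otherwise. So $\tau^i(n+1)-\tau^i(n)$ equals $0$ in case (1) and $1$ in case (2). Continuity follows from (1), since every $n\in\N_0$ has a zero digit.
\end{proof}

\begin{example}\label{ex:digit}
Let $\varphi(n)=\varphi_0(d(n))$, and put $a=\varphi_0(q-1)/\varphi_0(p-1)$. Here $D(m)$ depends only on the digits of $m$ up to its first zero. If the digits of $n$ begin with $i$ copies of $p-1$, followed by those digits of $m$, then $D(n)=a^iD(m)$. Hence two different values of $D$ prevent uniform continuity. So $\varphi$ is degenerate exactly when $D$ is constant, that is, when $f$ is a linear phase.

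In particular, take $f(n)=\e(\alpha s(n))$. Then $a=\e(-(p-q)\alpha)$, so the weight is non-degenerate whenever $(p-q)\alpha\notin\Z$.
\end{example}

\begin{example}
Let $\varphi(n)=-1$ if $d_0(n)=d_1(n)=p-1$, and $\varphi(n)=1$ otherwise. Then $f$ is a Rudin--Shapiro sequence in base $p/q$. If the digits of $n$ begin with $i\ge1$ copies of $p-1$ and two zeros, then $D(n)=(-1)^{i-1}$. Thus $\varphi$ is non-degenerate.
\end{example}

\section{The cube substitution}\label{sec:cube}

Fix $K\ge2$ and let $V=\{0,1\}^K$. For $t=(t_0,\dots,t_K)$ and $\omega\in V$, write
\[
t(\omega)=t_0+\omega_1t_1+\dots+\omega_Kt_K.
\]
For a complex number $z$, let $[z]_\omega$ denote $z$ if $\sum_i\omega_i$ is even, and $\overline z$ otherwise.

\subsection{The substitution and its operator}
Let $\mc D=\{0,\dots,p-1\}^{K+1}$, and let $\mc C$ be the finite set of \emph{carries} $c\in\N_0^V$ with all entries at most $(K+3)p\kappa$. For $r\in\mc D$, put
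\[
\pi_r(c)_\omega=\tau(c_\omega+r(\omega)).
\]
This is at most $(c_\omega+(K+1)p)/\beta$, so $\pi_r$ maps $\mc C$ into itself.

\begin{definition}
The \emph{cube substitution} $\varrho$ acts on the compact alphabet $\mc A=\Z_p^{K+1}\times\mc C$. The word $\varrho(t,c)$, which may be empty, lists all letters $(r+\beta t,c')$ with $r\in\mc D$ and $\pi_r(c')=c$. The \emph{twisted substitution operator} of a weight $\varphi$ is given by
\[
(TG)(a)=\frac1{|\mc D|}\sum_{a'\triangleleft\varrho(a)}\chi_1(a')G(a'),\qquad
\chi_\ell(t,c)=\prod_{\omega\in V}\big[f_\ell(t(\omega)+c_\omega)\big]_\omega ,
\]
where the sum runs over the letters of $\varrho(a)$.
\end{definition}

We think of $(t,c)$ as the cube with vertices $t(\omega)+c_\omega$. By Lemma \ref{lem:basic}(1), the map $\tau$ sends the vertices of each letter of $\varrho(a)$ to the vertices of $a$.

Let $\mc D_\ell=\{\sum_{j<\ell}\beta^jr_j\mid r_j\in\mc D\}$, which is a complete system of residues modulo $p^\ell$. For $v\in\mc D_\ell$, put $\pi_v(c)_\omega=\tau^\ell(c_\omega+v(\omega))$. Iterating the definition gives
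\begin{equation}\label{eq:iterate}
(T^\ell G)(t,c)=\frac1{|\mc D|^\ell}\sum_{v\in\mc D_\ell}\ \sum_{c'\colon\pi_v(c')=c}(\chi_\ell G)(v+\beta^\ell t,c').
\end{equation}
Every $t\in\N_0^{K+1}$ lies in $\mc D_\ell$ for all large $\ell$. Indeed, $t=r+\beta t'$ with $r\in\mc D$ and $t_i'=q\lfloor t_i/p\rfloor\le t_i/\beta$, and this process terminates.

For a Lipschitz function $G$ on $\mc A$, define
\[
\|G\|_0=\sup_t\sum_{c}|G(t,c)|,\qquad
\Lip(G)=\sup_{t\ne t'}\frac{\sum_c|G(t,c)-G(t',c)|}{\operatorname{dist}(t,t')},
\]
using the maximum metric on $\Z_p^{K+1}$.

\begin{lem}\label{lem:DF}
For $\ell\ge1$, we have $\|T^\ell G\|_0\le\|G\|_0$ and $\Lip(T^\ell G)\le p^{-\ell}\Lip(G)+2^KL\|G\|_0$.
\end{lem}

\begin{proof}
When \eqref{eq:iterate} is summed over $c$, each pair $(v,c')$ appears once. This gives the first bound. If $t\equiv t'\pmod{p^i}$, then $v+\beta^\ell t\equiv v+\beta^\ell t'\pmod{p^{\ell+i}}$. By \eqref{eq:dist}, the corresponding values of $\chi_\ell$ differ by at most $2^KLp^{-i}$, which gives the second.
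\end{proof}

\subsection{The spectral radius}
For $t\in\N_0^{K+1}$, put $\zeta(t)=\prod_{\omega}[f(t(\omega))]_\omega$. Cancellation will come from nearby cubes with different values of $\zeta$.

\begin{lem}\label{lem:zeta}
If $\varphi$ is non-degenerate, then $\zeta$ is not $p$-adically uniformly continuous.
\end{lem}

\begin{proof}
Choose non-negative integers $N_0<\dots<N_{K-2}$ such that the digits of $N_i$ begin with $i$ copies of $p-1$ and then a zero. Let $\mc N$ be the set of integers $n>N_{K-2}$ whose first $K-1$ digits equal $p-1$. This is an arithmetic progression of difference $p^{K-1}$. For $n\in\mc N$, consider
\[
t=(N_0,\ N_1-N_0,\ \dots,\ N_{K-2}-N_{K-3},\ n-N_{K-2},\ 1).
\]
By Lemma \ref{lem:basic}(2), $p^{i-1}$ divides $t_i$ for $1\le i\le K-1$. Since $t_K=1$, the number $\zeta(t)$ is a product of factors $D(t(\omega',0))^{\pm1}$, one for each $\omega'\in\{0,1\}^{K-1}$.

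If the first zero of $\omega'$ is in position $i$, then $t(\omega',0)\equiv N_{i-1}\pmod{p^i}$. This vertex has a zero among its first $K-1$ digits, so its factor is uniformly continuous in $n$ by Lemma \ref{lem:D}(1). The remaining vertex, for $\omega'=(1,\dots,1)$, is $n$ itself.

Suppose that $\zeta$ is uniformly continuous. Then $D$ is uniformly continuous on $\mc N$, and by Lemma \ref{lem:D}(2) so is $D\circ\tau^{K-1}$. The map $\tau^{K-1}$ multiplies distances in $\mc N$ by $p^{K-1}$, and its image is a progression of difference $q^{K-1}$. Hence $D$ is uniformly continuous on this progression, which is $p$-adically dense in $\N_0$. As $D$ is continuous on $\N_0$, it is uniformly continuous there, a contradiction.
\end{proof}

We shall need to perturb the weight slightly. For a weight $\psi$, write $f^\psi_j$ for the associated products.

\begin{theorem}\label{thm:gap}
Let $\varphi$ be non-degenerate. There are $b,\varepsilon_0,C>0$ with the following property. If $\psi$ is a weight with Lipschitz constant $L$ and $\|\psi-\varphi\|_\infty\le\varepsilon_0$, then its operator satisfies
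\[
\|T^wG\|_0\le Cp^{-bw}\|G\|_*,\qquad\text{where }\ \|G\|_*=\max\Big\{\|G\|_0,\frac{\Lip(G)}{2^{K+2}L}\Big\}.
\]
Consequently, for all $c\in\mc C$ and $w\ge1$,
\begin{equation}\label{eq:cubeavg}
\Big|\int_{\Z_p^{K+1}}\prod_{\omega\in V}\big[f_w^\psi(t(\omega)+c_\omega)\big]_\omega\dd t\Big|\le Cp^{-bw}.
\end{equation}
\end{theorem}

\begin{proof}
Take $\psi=\varphi$ at first, and let $\|G\|_*\le1$. By Lemma \ref{lem:DF}, we have $\Lip(T^\ell G)\le\frac34\,2^{K+2}L$ for every $\ell\ge1$. We will find an $\ell$ for which $\|T^\ell G\|_0$ is also bounded away from $1$.

By Lemma \ref{lem:zeta}, there is an $\eta>0$ such that, for every $j$, we can find $t^1,t^2\in\N_0^{K+1}$ with
\[
t^1\equiv t^2\pmod{p^j},\qquad|\zeta(t^1)-\zeta(t^2)|\ge\eta .
\]
The latter implies $|\zeta(t^1)+\zeta(t^2)|\le2-\eta^2/4$. Choose $\ell_0$ so that $\tau^{\ell_0}$ sends every entry of every carry to $0$. Choose $\ell_1$ so that $t^1,t^2\in\mc D_{\ell_1}$ and $\tau^{\ell_1}$ sends every vertex $t^i(\omega)$ to $0$. Put $\ell=\ell_0+\ell_1+j$ and $v^i=\beta^{\ell_0}t^i\in\mc D_\ell$.

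Fix $t\in\Z_p^{K+1}$, $c'\in\mc C$ and $\omega\in V$, and let $n_i=c'_\omega+v^i(\omega)+\beta^\ell t(\omega)$. Then
\[
\tau^{\ell_0}n_i=t^i(\omega)+\beta^{\ell_1+j}t(\omega),\qquad
\tau^{\ell_0+\ell_1}n_i=\beta^jt(\omega),\qquad \tau^\ell n_i=t(\omega).
\]
Thus $\pi_{v^1}$ and $\pi_{v^2}$ both send every carry to $0$. Moreover,
\[
f_\ell(n_i)=f_{\ell_0}(n_i)\cdot f_{\ell_1}\big(t^i(\omega)+\beta^{\ell_1+j}t(\omega)\big)\cdot f_j(\beta^jt(\omega)).
\]
By \eqref{eq:dist}, the first factors for $i=1,2$ differ by at most $Lp^{-j}$, and the second factor is within $Lp^{-j}$ of $f(t^i(\omega))$. The third does not depend on $i$. Writing $a^i=(v^i+\beta^\ell t,c')$, we obtain
\[
|\chi_\ell(a^1)+\chi_\ell(a^2)|\le2-\eta^2/4+O(p^{-j}),
\]
with a constant depending only on $K$ and $L$. The $p$-adic coordinates of $a^1$ and $a^2$ are within $p^{-j}$ of each other, so
\begin{equation}\label{eq:pair}
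\sum_{c'\in\mc C}|(\chi_\ell G)(a^1)+(\chi_\ell G)(a^2)|\le2-\eta^2/4+O(p^{-j}).
\end{equation}
Fix $j$ so large that the right-hand side is at most $2-\eta^2/5$. This also fixes $\ell$.

Replacing $\varphi$ by $\psi$ changes $\chi_\ell$ by at most $2^K\ell\varepsilon_0$. So for small $\varepsilon_0$, the left-hand side of \eqref{eq:pair} remains at most $2-\eta^2/8$. Now sum the absolute value of \eqref{eq:iterate} over $c$. The terms $v^1,v^2$ both contribute only to $c=0$ and are bounded together by \eqref{eq:pair}. Every other $v$ contributes at most $1$ before normalisation. Therefore
\[
\|T^\ell G\|_0\le1-\tfrac18\eta^2|\mc D|^{-\ell}.
\]
So $T^\ell$ is a strict contraction for $\|\cdot\|_*$, uniformly in $\psi$. As $T$ does not increase $\|\cdot\|_0$, the first claim follows.

Finally, let $G$ be the indicator function of $\Z_p^{K+1}\times\{c\}$, so that $\|G\|_*=1$. By \eqref{eq:iterate}, the integral in \eqref{eq:cubeavg} equals $\sum_{c''}\int(T^wG)(t,c'')\dd t$, which is at most $\|T^wG\|_0$ in modulus.
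\end{proof}

\section{Windows of digits}\label{sec:win}

From now on, $\varphi$ is a fixed non-degenerate weight and $x$ is large. Implied constants depend only on $p$, $q$ and $\varphi$. Put
\[
k=\lceil1000\lambda^2\rceil,\qquad K=2k-1,\qquad\varepsilon=\min\{1/2,\ b/2^{K+3}\},
\]
where $b$ is given by Theorem \ref{thm:gap} for this $K$. We divide the digits into $k$ windows of length $w$, each with a margin of length $u$, and set
\[
w=\Big\lfloor\frac{\log_\beta x}k\Big\rfloor+1,\quad u=\lfloor\varepsilon w\rfloor,\quad
Y=\beta^u,\quad U=p^u,\quad Q=p^{w+2u}.
\]
These choices give
\begin{equation}\label{eq:sizes}
x<\beta^{kw}\ll x,\qquad x^{\varepsilon/k}\ll Y\le U\le Q\le Q^\lambda\ll x^{1/500}.
\end{equation}

Define $\psi(n)=\varphi(\bar n)$, where $\bar n\in\{0,\dots,U-1\}$ is the residue of $n$ modulo $U$. This is a weight with Lipschitz constant $L$, and $\|\psi-\varphi\|_\infty\le L/U$. The function $F=f_w^\psi$ has period $p^{w+u}$.

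\begin{definition}
Let $\Phi$ and $\Phi_0$ be the functions on $\R/\Z$ obtained by linear interpolation from the values
\[
\Phi\Big(\frac mQ\Big)=F(\tau^um),\qquad\Phi_0\Big(\frac m{q^up^{w+u}}\Big)=F(m)\qquad(m\in\Z).
\]
Put $\Phi_i=\Phi$ for $1\le i<k$, and
\[
\theta_i=\frac{\beta^{u-iw}}Q\quad(0\le i<k),\qquad\widetilde f(z)=\prod_{i=0}^{k-1}\Phi_i(\theta_iz).
\]
\end{definition}

The function $\Phi$ is well defined because $\tau^u(m+Q)=\tau^u(m)+q^up^{w+u}$. Each $\Phi_i$ is bounded by $1$ and has Lipschitz constant $2Q$.

\begin{prop}\label{prop:approx}
We have $\sum_{1\le z\le x}|f(z)-\widetilde f(z)|\ll xY^{-1}\log x$.
\end{prop}

\begin{proof}
For $z\le x$ we have $\tau^{kw}z=0$, so $f(z)=\prod_{i<k}F(\tau^{iw}z)+O(w/U)$. Also, $\Phi_0(\theta_0z)=F(z)$. It remains to show that for each $i\ge1$, the equality $\Phi(\theta_iz)=F(\tau^{iw}z)$ fails for only $O(x/Y)$ values of $z$.

Put $j=iw-u$ and $y=z\beta^{-j}=Q\theta_iz$. By Lemma \ref{lem:basic}(3), the interval $[y-\kappa,y+1]$ contains $\tau^jz$, as well as $\lfloor y\rfloor$ and $\lfloor y\rfloor+1$. If $\tau^u$ is constant on the integers of this interval, the equality holds. Otherwise, $y$ is within $\kappa+1$ of an integer $m$ with $\tau^u(m+1)\ne\tau^u(m)$.

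Since $\tau^u$ is non-decreasing and integer valued, there are $O(x\beta^{-j-u}+1)$ such $m$ in the relevant range. Each accounts for $O(\beta^j)$ values of $z$. The total is $O((x+\beta^{iw})/Y)=O(x/Y)$.
\end{proof}

Recall that the Gowers norm of a function on $\R/\Z$ is defined by
\[
\|\Phi\|_{\mc U^K}^{2^K}=\int_{(\R/\Z)^{K+1}}\prod_{\omega\in V}[\Phi(y(\omega))]_\omega\dd y,
\]
and that it is non-decreasing in $K$.

\begin{prop}\label{prop:gowers}
We have $\|\Phi\|_{\mc U^K}\ll U^{-8}$.
\end{prop}

\begin{proof}
Write $Qy_i=Ut_i+v_i$, with $t_i\in\{0,\dots,p^{w+u}-1\}$ and $v_i\in[0,U)$, and fix $v$. Then $\Phi(y(\omega))$ is a convex combination, with coefficients independent of $t$, of the two numbers
\[
F\big(q^ut(\omega)+\tau^um\big),\qquad m\in\{\lfloor v(\omega)\rfloor,\lfloor v(\omega)\rfloor+1\}.
\]
Put $g_0=\lfloor v_0/Y-\kappa-1\rfloor$ and $g_i=\lfloor v_i/Y\rfloor$ for $i\ge1$. By Lemma \ref{lem:basic}(3), we have $\tau^um=g(\omega)+c_\omega$ with $0\le c_\omega\le K+\kappa+3$. So any choice of $m$ at each vertex defines a carry $c\in\mc C$.

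The vector $q^ut+g$ is uniformly distributed modulo $p^{w+u}$, which is a period of $F$. Hence the average over $t$ is a convex combination of integrals of the form \eqref{eq:cubeavg}. Thus $\|\Phi\|_{\mc U^K}\ll p^{-bw/2^K}\le U^{-8}$.
\end{proof}

\section{Removing windows}\label{sec:rem}

Put $\delta=1/(QY)$, and write $\|\cdot\|$ for the distance to the nearest integer. Shifting the argument of $\Phi_i$ by at most $\delta$ changes its value by at most $2/Y$. We look for shifts that leave one window almost fixed, whilst moving a distinguished window freely.

\subsection{Control by a single window}

\begin{definition}
For a finite non-empty set $B\subset\Z$ and $\gamma\in\R$, the \emph{concentration} of $\gamma B$ is
\[
\Delta(B,\gamma)=\sup_I\frac{\#\{h\in B\mid\gamma h\in I\}}{\delta|B|},
\]
where $I$ runs over the closed arcs of length $\delta$ in $\R/\Z$.
\end{definition}

If $h\in B$ and $\xi\in[0,\delta]$ are independent and uniform, then $\gamma h+\xi$ has a density on $\R/\Z$ bounded by $\Delta(B,\gamma)$. In particular, $\Delta(B,\gamma)\ge1$.

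\begin{prop}\label{prop:remove}
Let $2\le r\le K$. For $1\le i\le r$, let $B_i\subset[0,H]$ be a non-empty set of integers, and let $\Psi_i$ be a function on $\Z$, bounded by $1$, with
\[
|\Psi_i(m+h)-\Psi_i(m)|\le2/Y\qquad(m\in\Z,\ h\in B_i).
\]
Then, for all $\gamma,\vartheta\in\R$ and every interval $J$ of at most $M$ integers,
\[
\Big|\sum_{m\in J}\Phi(\gamma m)\e(\vartheta m)\prod_{i=1}^r\Psi_i(m)\Big|\ll H+\frac MY+\frac M{U^8}\max_i\Delta(B_i,\gamma).
\]
\end{prop}

\begin{proof}
Choose $h_i\in B_i$ and $\xi_i\in[0,\delta]$ uniformly and independently, and put $y_i=\gamma h_i+\xi_i$. Replace $m$ by $m+h_1+\dots+h_r$, at a cost of $O(H)$, and average. With a further error $O(1/Y)$ for each $m$, we may delete $h_i$ from the argument of $\Psi_i$, and replace the argument of $\Phi$ by $\gamma m+y_1+\dots+y_r$.

Fix $m$. The factor $\e(\vartheta(m+\sum_ih_i))$ splits into functions of one variable. As $r\ge2$, the resulting average therefore has the form
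\[
S=\mathbb E\ \Phi(\gamma m+y_1+\dots+y_r)\prod_{i=1}^rW_i,
\]
where $|W_i|\le1$ and $W_i$ does not depend on $(h_i,\xi_i)$. Applying Cauchy--Schwarz once in each variable gives the box norm inequality (see \cite[App.~B]{GT})
\[
|S|^{2^r}\le\mathbb E\prod_{\omega\in\{0,1\}^r}\big[\Phi(\gamma m+y_1^{\omega_1}+\dots+y_r^{\omega_r})\big]_\omega,
\]
where $y_i^0,y_i^1$ are independent copies of $y_i$.

For fixed $(y_i^0,y_i^1)$, the average over the other variables is a power of a box norm in $r-1\ge1$ variables, and so is non-negative. We may thus replace the law of $(y_i^0,y_i^1)$ by Haar measure, at the cost of a factor $\Delta(B_i,\gamma)^2$. Doing so for each $i$ in turn yields
\[
|S|^{2^r}\le\|\Phi\|_{\mc U^r}^{2^r}\prod_i\Delta(B_i,\gamma)^2 .
\]
Since $2r\le2^r$ and $\|\Phi\|_{\mc U^r}\le\|\Phi\|_{\mc U^K}$, Proposition \ref{prop:gowers} completes the proof.
\end{proof}

\subsection{The choice of shifts}
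We distinguish the window $i_*=\lfloor k/3\rfloor$ and write $\theta_*=\theta_{i_*}$. By \eqref{eq:sizes},
\[
x^{0.33}\ll1/\theta_*\ll x^{0.34}.
\]
Let $1\le N\le x^{2/3}$, and write $n\sim N$ for $N\le n<2N$. Put
\[
H=x^{1/10}\max\{1,x^{2/5}/N\},\qquad Z=HN,\qquad H'=\frac{\delta H}{2Q^\lambda}.
\]
Then $x^{1/2}\le Z\le x^{23/30}$. For large $x$, we also have $\delta^2H\ge2$, $\delta H'\ge1$ and $\theta_*H'N\ge1$. We call the window $i$ \emph{low} if $\theta_iZ\ge Q^\lambda$, and \emph{high} otherwise. The window $i_*$ is low.

We use the following elementary count several times. If $0<\gamma\le\eta\le1$ and $\gamma X\ge1$, then for every interval $J$ of length $X$,
\begin{equation}\label{eq:slow}
\#\{\nu\in J\cap\Z\mid\|\gamma\nu\|\le\eta\}\ll\eta X .
\end{equation}
Indeed, $\gamma\nu$ passes near $O(\gamma X)$ integers, and stays near each for $O(\eta/\gamma)$ steps.

The next lemma says that two low windows are nearly independent, even when they are adjacent.

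\begin{lem}\label{lem:two}
If $i<j$ are low, then
\[
\#\{1\le z\le2Z\mid\|\theta_iz\|\le1/Q,\ \|\theta_jz\|\le1/Q\}\ll ZU^3/Q^2.
\]
\end{lem}

\begin{proof}
Put $\ell=(j-i)w$, so that $\theta_i=\beta^\ell\theta_j$, and let $X=2\theta_iZ+1\ge\beta^\ell Q^\lambda$. For $z$ as in the statement, let $\nu\in[0,X]$ be the integer nearest to $\theta_iz$. Then $\|\nu\beta^{-\ell}\|\le2/Q$. Each $\nu$ arises from at most $2\beta^{iw-u}+1\ll Y/(Q\theta_i)$ values of $z$.

If $\beta^\ell\ge Q$, there are $O(X/Q)$ such $\nu$, by \eqref{eq:slow}. Otherwise, $p^\ell=\beta^{\lambda\ell}<Q^\lambda\le X$. As $p$ and $q$ are coprime, $\nu q^\ell/p^\ell$ runs through all multiples of $p^{-\ell}$ modulo one in each period. So there are $O(X(Q^{-1}+p^{-\ell}))$ such $\nu$. Since $p^{-\ell}\le p^{-w}=U^2/Q$, both bounds are $O(\theta_iZU^2/Q)$. The result follows from $Y\le U$.
\end{proof}

For $\gamma\in\R$, write $B(\gamma)=\{h\in\Z\cap[0,H]\mid\|\gamma h\|\le\delta\}$. For $n\sim N$, put
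\[
B_i(n)=\begin{cases}B(\theta_in)&\text{if $i$ is low},\\ \Z\cap[0,H']&\text{if $i$ is high}.\end{cases}
\]
In both cases, $\|\theta_inh\|\le\delta$ for all $h\in B_i(n)$.

\begin{prop}\label{prop:conc}
The following estimates hold.
\begin{enumerate}
\item For $i\ne i_*$, we have $\sum_{n\sim N}\Delta(B_i(n),\theta_*n)\ll NU^6$.
\item If $N\ge x^{2/5}$, then $\sum_{n\sim N}\Delta(B(\gamma),\theta_*n)\ll N$, uniformly in $\gamma\in\R$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the integers $h\in[0,H]$ for which $\gamma h$ lies in a given arc of length $\delta$. Subtracting the least of them maps them injectively into $B(\gamma)$. It follows that $|B(\gamma)|\ge\delta H/2$. It also follows that the set $B'(\gamma)$, defined with $2\delta$ in place of $\delta$, has at most $4|B(\gamma)|$ elements. The same subtraction gives
\begin{equation}\label{eq:diff}
\Delta(B(\gamma),\theta_*n)\le\frac{1+\#\{h\in B'(\gamma)\mid h\ge1,\ \|\theta_*nh\|\le\delta\}}{\delta|B(\gamma)|}.
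\end{equation}

For (1), note that $U$ is at least a fixed power of $x$, up to a constant. So every $z\le x$ has $O(U)$ divisors. Suppose first that $i$ is low. Take $\gamma=\theta_in$ in \eqref{eq:diff}, and count the pairs $(n,h)$ according to $z=nh$. Since $2\delta\le1/Q$, Lemma \ref{lem:two} gives
\[
\sum_{n\sim N}\Delta(B_i(n),\theta_*n)\ll\frac{N+ZU^4/Q^2}{\delta^2H}\ll N+NU^4Y^2\ll NU^6 .
\]
If $i$ is high, we again subtract the least element and count by $z=nh\le2H'N$. As $\theta_*\le\delta$, we may use \eqref{eq:slow}. This bounds the sum by $O\big((N+U\delta H'N)/(\delta H')\big)=O(NU)$.

For (2), we have $H=x^{1/10}$. Each $h\in[1,H]$ satisfies $\theta_*h\le\delta$ and $\theta_*hN\ge1$. So, by \eqref{eq:slow}, only $O(\delta N)$ values of $n\sim N$ have $\|\theta_*nh\|\le\delta$. Summing \eqref{eq:diff} gives
\[
\sum_{n\sim N}\Delta(B(\gamma),\theta_*n)\ll\frac{N+\delta N|B'(\gamma)|}{\delta|B(\gamma)|}\ll N.\qedhere
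\]
\end{proof}

\section{Sums over primes}\label{sec:primes}

We can now bound the linear and bilinear sums that arise from Vaughan's identity.

\begin{prop}\label{prop:sums}
Let $\vartheta\in\R$ and $1\le N\le x^{2/3}$.
\begin{enumerate}
\item For any intervals $J_n\subset[1,x/n]$,
\[
\sum_{n\sim N}\Big|\sum_{m\in J_n}\widetilde f(mn)\e(\vartheta mn)\Big|\ll\frac xY .
\]
\item If $N\ge x^{2/5}$ and $|a_m|,|b_n|\le1$, then
\[
\Big|\sum_{n\sim N}\sum_{m\le x/n}a_mb_n\widetilde f(mn)\e(\vartheta mn)\Big|\ll\frac x{\sqrt Y}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $M=x/N$, and note that $H\le Mx^{-7/30}\ll M/Y$.

For (1), Proposition \ref{prop:conc}(1) and Markov's inequality show that all but $O(N/U)$ values of $n\sim N$ satisfy $\Delta(B_i(n),\theta_*n)\le U^7$ for every $i\ne i_*$. For such $n$, apply Proposition \ref{prop:remove} with $\gamma=\theta_*n$, the $k-1$ functions $m\mapsto\Phi_i(\theta_inm)$ for $i\ne i_*$, and the sets $B_i(n)$. The inner sum is then $O(M/Y)$. The remaining $n$ contribute $O(MN/U)$ in total.

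For (2), Cauchy--Schwarz in $m$ bounds the square of the sum by
\[
M\sum_{n'\sim N}\sum_{n\sim N}\Big|\sum_{m\le x/\max\{n,n'\}}\widetilde f(mn)\overline{\widetilde f(mn')}\,\e(\vartheta(n-n')m)\Big| .
\]
Fix $n'$. We apply Proposition \ref{prop:remove} as before, adding the $k$ functions $m\mapsto\overline{\Phi_i(\theta_in'm)}$ and the sets $B(\theta_in')$. This makes $2k-1=K$ functions in all. The new sets do not depend on $n$. So, by both parts of Proposition \ref{prop:conc}, all $K$ concentrations are at most $U^7$ for all but $O(N/U)$ values of $n$. The sum over $n$ is therefore $O(MN/Y)$, and the whole expression is $O(x^2/Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:approx}, replacing $f$ by $\widetilde f$ costs $O(xY^{-1}\log^2x)$. The case $A=1$ is then Proposition \ref{prop:sums}(1) with $N=1$.

For the other cases, put $y=x^{1/3}$ and discard the integers $z\le y$. Vaughan's identities \cite[Sec.~13.4]{IK} state that, for $z>y$,
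\begin{align*}
\Lambda(z)&=\sum_{\substack{a\mid z\\a\le y}}\mu(a)\log\frac za-\sum_{\substack{aa'\mid z\\a,a'\le y}}\mu(a)\Lambda(a')+\sum_{\substack{aa'\mid z\\a,a'>y}}\mu(a)\Lambda(a'),\\
\mu(z)&=-\sum_{\substack{aa'\mid z\\a,a'\le y}}\mu(a)\mu(a')+\sum_{\substack{aa'\mid z\\a,a'>y}}\mu(a)\mu(a').
\end{align*}
Multiply by $\widetilde f(z)\e(\vartheta z)$ and sum over $y<z\le x$. All coefficients below are $x^{o(1)}$, by the divisor bound.

Every term except the last in each identity leads to a sum as in Proposition \ref{prop:sums}(1), with $n=a$ or $n=aa'\le x^{2/3}$. The logarithm is removed by partial summation. After a dyadic decomposition, these terms contribute at most $x^{1+o(1)}/Y$.

The last term leads to a bilinear sum in $n=a'$ and $m=z/a'$, with $mn\le x$ and $m,n\le x^{2/3}$. The range $m,n<x^{2/5}$ contributes at most $x^{4/5+o(1)}$. The range $n\ge x^{2/5}$ is covered by Proposition \ref{prop:sums}(2), and so is the range $n<x^{2/5}\le m$ after exchanging the variables.

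Altogether, the sum is at most $x^{1+o(1)}Y^{-1/2}+x^{4/5+o(1)}$, uniformly in $\vartheta$. Since $Y\gg x^{\varepsilon/k}$, we may take $\sigma=\varepsilon/(3k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gelfond}]
Suppose that $(p-q)\alpha\notin\Z$. By Example \ref{ex:digit}, Theorem \ref{thm:main} applies to $f(n)=\e(\alpha s(n))$. Discarding proper prime powers and summing by parts, we obtain
\[
\sum_{\varpi\le x}\e(\alpha s(\varpi))\ll x^{1-\sigma}
\]
for some $\sigma=\sigma(\alpha)>0$. The statement for irrational $\alpha$ now follows from Weyl's criterion.

For the first statement, write the indicator function of $s(\varpi)\equiv a\pmod m$ as
\[
\frac1m\sum_{j=0}^{m-1}\e\Big(\frac{j(s(\varpi)-a)}m\Big).
\]
We have $(p-q)j/m\in\Z$ exactly when $m/g$ divides $j$. These terms sum to $g/m$ if $s(\varpi)\equiv a\pmod g$, and to $0$ otherwise. As $s(\varpi)\equiv q\varpi\pmod g$, they give the main term. Each remaining $j$ contributes $O(x^{1-\sigma})$ by the estimate above.
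\end{proof}

Our argument treats each fixed modulus, but does not reach individual values of $s$. In the Zeckendorf system, every large integer is the digit sum of a prime \cite{DMS}, which suggests the following.

\begin{question}
Is every sufficiently large integer the sum of the base $3/2$ digits of some prime?
\end{question}

\end{document}
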